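# An induced grid theorem for graphs with no induced star

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $K_{1,t}$-free graph with no $k\times k$ grid induced minor has tree-independence number at most $(kt)^{O(1)}$. This confirms, with a polynomial bound, a conjecture of Dallard, Krnc, Kwon, Milanič, Munaro, Štorgel and Wiederrecht. The same method gives a fully polynomial form of Korhonen's induced grid theorem and an induced Menger theorem for $K_{1,t}$-free graphs. In the other direction, we construct $n$-vertex graphs that exclude a fixed wall and a fixed complete bipartite graph as induced minors and have tree-independence number $2^{\Omega(\sqrt{\log n})}$. This disproves a conjecture of Chudnovsky, E S and Lokshtanov.

## 1. Introduction

Brešar, Hartinger, Kos and Milanič [5] observed that 1-perfectly orientable graphs excluding a fixed minor have bounded treewidth, because they exclude a planar graph as an induced minor. They asked whether bounded clique number already suffices. Dallard, Milanič and Štorgel [14] showed that it does, and later that these graphs have bounded *tree-independence number*. This parameter, written $\operatorname{tree-\alpha}(G)$, is the least $d$ such that $G$ has a tree decomposition in which every bag has independence number at most $d$ [14, 23].

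The general question is when excluding a planar induced minor forces small tree-independence number. Two main conjectures address it. A graph is *$K_{1,t}$-free* if it has no induced $K_{1,t}$.

**Conjecture A** (Dallard et al. [13]). For every planar graph $H$ and every $t$, the $K_{1,t}$-free graphs with no $H$ induced minor have bounded tree-independence number.

**Conjecture B** (Chudnovsky, E S and Lokshtanov [11]). For every $t$, the $n$-vertex graphs with neither $K_{t,t}$ nor the $t\times t$ wall as an induced minor have tree-independence number $(\log n)^{O_t(1)}$.

Conjecture A was known for graphs of bounded degree [19] and for outerstring graphs [2]. It was also known for special $H$, including wheels [7], subdivided ladders [8] and apex-forests [18]. In general the best bound was polylogarithmic in the number of vertices [10]. For Conjecture B, the best upper bound is $2^{O((\log n)^{1-\varepsilon})}$ with $\varepsilon=\varepsilon(t)>0$ [9]. The known lower bound was $\Omega(\log n)$, from layered wheels [22].

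We prove Conjecture A and disprove Conjecture B. In the following statements $c$ is an absolute constant, and $k,t,\Delta\ge2$ are integers.

**Theorem 1.** *Every $K_{1,t}$-free graph with no $k\times k$ grid induced minor has tree-independence number at most $(kt)^c$.*

Every planar graph is an induced minor of a grid, so Conjecture A follows. On the way we prove the following.

**Theorem 2.** *Every graph of maximum degree at most $\Delta$ with no $k\times k$ grid induced minor has treewidth at most $(k\Delta)^c$.*

Korhonen's bound [19] is $O(k^{10}+2^{\Delta^5})$. A bound polynomial in $\Delta$, with exponent depending on $k$, was proved in [4] for graphs excluding a biclique subgraph, and recently in [24] for all graphs.

**Theorem 3.** *Let $G$ be $K_{1,t}$-free and let $A,B\subseteq V(G)$. Then either $G$ has $k$ pairwise anticomplete $A$–$B$ paths, or there is a set $Z$ of at most $(kt)^c$ vertices such that $N[Z]$ meets every $A$–$B$ path.*

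Such a theorem was known for bounded degree, with exponential dependence on the degree [15, 17]. Hickingbotham and Joret [18] proved a version for $K_{1,t}$-free graphs excluding an apex-forest as an induced minor. The analogous statement for paths at distance at least three in general graphs is false [20].

**Theorem 4.** *There is an integer $t$ such that, for infinitely many $n$, some triangle-free $n$-vertex graph has neither $K_{t,t}$ nor the $t\times t$ wall as an induced minor, and has tree-independence number at least $2^{\sqrt{2\log_2 n}-7}$.*

By known implications (see [18, §1]), Theorem 1 has two algorithmic consequences for every fixed planar $H$ and fixed $t$.

- Maximum Weight Independent Set is solvable in polynomial time on $K_{1,t}$-free graphs with no $H$ induced minor. Without the excluded star it can be NP-hard [3].
- One can test in polynomial time whether a $K_{1,t}$-free graph has an $H$ induced minor.

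**Method.** We grow a connected induced subgraph by augmenting paths. After each augmentation we discard the unused vertices near the new points of attachment. This keeps the chromatic number bounded, but the discarded vertices might block later augmentations. The main new idea, Lemma 5, is to add a few extra paths at each step so that every later small cut is affected by only boundedly many points of attachment.

## 2. Preliminaries

Graphs are finite and simple. A vertex set is *connected* if it induces a nonempty connected graph. Two sets are *anticomplete* if they are disjoint and no edge joins them. We write $N^r[Z]$ for the set of vertices at distance at most $r$ from $Z$, and put $N[Z]=N^1[Z]$ and $N(Z)=N[Z]\setminus Z$. We write $\alpha(S)$ for the independence number of the graph induced by $S$.

We use five results from the literature. The last two are needed only for Theorem 4.

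**(R1)** (The polynomial grid theorem [6].) There is an integer $b$ such that, for $w\ge2$, every graph of treewidth at least $w^b$ has a subgraph of maximum degree at most 3 and treewidth at least $w$.

**(R2)** ([19].) For every $d$ there is $C$ such that every graph of maximum degree at most $d$ and treewidth at least $Ck^{10}$ has a $k\times k$ grid induced minor.

**(R3)** ([15, 17].) For every $d$ there is $C$ such that every graph of maximum degree at most $d$ with $Ck$ disjoint $A$–$B$ paths has $k$ pairwise anticomplete $A$–$B$ paths.

**(R4)** ([1].) For every $w$, every graph with a sufficiently large wall as an induced minor has an induced subgraph of maximum degree at most 4 and treewidth at least $w$. This subgraph can be taken to be a subdivided wall or the line graph of one.

**(R5)** ([12].) For all $r,l$ there is $t$ with the following property. If $G$ has a $K_{t,t}$ induced minor but no $r\times r$ wall induced minor, then there are distinct vertices $u,v$ and $l$ pairwise anticomplete paths in $G-\{u,v\}$, each containing a neighbour of $u$ and a neighbour of $v$.

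## 3. One augmentation

A *cut* of a vertex set $U$ is a partition $(L,R)$ of $U$. Its *edges* are the edges between $L$ and $R$, and its *order* is their number. For disjoint nonempty $A,B\subseteq U$, an *$A$–$B$ cut* is a cut with $A\subseteq L$ and $B\subseteq R$. Let $\lambda_U(A,B)$ be the minimum order of such a cut. By Menger's theorem, this is the maximum number of edge-disjoint $A$–$B$ paths inside $U$.

A *$U$-ear* from $u$ to $u'$ is a walk $u\,x_1\cdots x_p\,u'$ with $p\ge1$ such that:

- $u,u'\in U$, where $u=u'$ is allowed;
- $x_1\cdots x_p$ is a path disjoint from $U$;
- none of $x_2,\dots,x_{p-1}$ has a neighbour in $U$.

We call $x_1,x_p$ its *feet*, and the possibly empty path $x_2\cdots x_{p-1}$ its *middle*. An ear *crosses* $(L,R)$ if one of $u,u'$ is in $L$ and the other is in $R$.

**Lemma 5.** *Let $H$ be a connected graph and let $U\subseteq V(H)$ be connected. Let $A,B\subseteq U$ be disjoint and nonempty, with $j:=\lambda_U(A,B)\le q$. Suppose that every $A$–$B$ cut of $U$ of order $j$ is crossed by a $U$-ear. Then there is a connected set $U'\supseteq U$ such that, with $X=U'\cap N(U)$:*

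*(a) $\lambda_{U'}(A,B)>j$.*

*(b) $H[U'\setminus N[U]]$ has maximum degree at most 18, and $|N^2[x]\cap X|\le60$ for every $x\in X$.*

*(c) Let $W$ be any connected set with $U'\subseteq W\subseteq V(H)$, and let $(L,R)$ be any cut of $W$ of order at most $q$. Let $Y$ be the set of all internal vertices of all $W$-ears crossing $(L,R)$. Then $|N^2[Y]\cap X|\le3312\,q^5$.*

**Proof.**

*Step 1: levels in $U$.* Since $U$ is connected, $j\ge1$. Fix edge-disjoint paths $P_1,\dots,P_j$ in $H[U]$, directed from $A$ to $B$. Define a digraph $D$ on $U$ with the following arcs:

- both orientations, with length 0, of each edge of $H[U]$ that lies on no $P_a$;
- the reverse, with length 0, of each edge of each $P_a$;
- an arc $u\to u'$ of length 1 for each $U$-ear from $u$ to $u'$.

An $A$–$B$ cut $(L,R)$ of $U$ has order $j$ exactly when each of its edges is traversed from $L$ to $R$ by some $P_a$. Equivalently, no arc of length 0 goes from $L$ to $R$. The hypothesis therefore implies that every $A$–$B$ cut has an arc of $D$ from $L$ to $R$. So the distance $d^*$ from $A$ to $B$ in $D$ is finite.

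Define the *level* of $u\in U$ by
$$\ell(u)=\min\{d^*,\operatorname{dist}_D(A,u)\}.$$
The definition of $D$ gives:

**(1)** The levels of the two ends of a $U$-ear differ by at most 1.

**(2)** The level is nondecreasing along each $P_a$. Every other edge of $H[U]$ joins vertices of equal level.

Consider a component of the graph induced by the vertices of $U$ of one level. Either it is all of $U$, or it has an edge to a vertex of $U$ of another level. By (2), in both cases it meets some $P_a$. Choose one such index $a$, and call it the *label* of every vertex of the component.

A $U$-ear from $u$ to $u'$ has *level* $\ell(u)$. Its *type* is the ordered pair of labels of $u$ and $u'$. There are at most $j^2$ types.

*Step 2: levels outside $U$.* For $v\in N(U)$ put $T(v)=N(v)\cap U$. For $v$ in a component $C$ of $H-N[U]$ put $T(v)=\bigcup_{x\in N(C)}T(x)$. These sets are nonempty because $H$ is connected. For $v\notin U$ define
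$$\ell(v)=\min\{\ell(u):u\in T(v)\}.$$

If $v,v'\notin U$ are equal or adjacent, then there is a $U$-ear from any vertex of $T(v)$ to any vertex of $T(v')$. Likewise, if $v$ is an internal vertex of a $U$-ear starting at $u$, then there is a $U$-ear from $u$ to any vertex of $T(v)$. Hence (1) gives:

**(3)** The level is constant on each component of $H-N[U]$. It changes by at most 1 along each edge with an end outside $U$.

**(4)** Every vertex of a $U$-ear of level $n$ has level in $\{n-1,n,n+1\}$.

A path of length at most 2 between vertices outside $U$ has no edge inside $U$. So (3) implies:

**(5)** Two vertices outside $U$ at distance at most 2 have levels differing by at most 2.

*Step 3: choosing ears.* Take a shortest directed path from $A$ to $B$ in $D$. Its arcs of length 1 correspond to ears of levels $0,1,\dots,d^*-1$. Call these the *augmenting ears*.

For each type $\tau$, list in increasing order the integers that occur as the level of a $U$-ear of type $\tau$. Split this list into consecutive *blocks* of exactly $j^2$ entries, leaving fewer than $j^2$ entries over at the end. Each integer lies in at most $j^2$ blocks, at most one for each type. By Hall's theorem, the blocks of all types together have a system of distinct representatives. For each block, choose an ear of its type whose level is its representative. Call these the *linking ears*.

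We have chosen at most two ears of each level. Replace each nonempty middle of a chosen ear by a shortest path of $H-N[U]$ with the same ends. This changes neither levels nor types. Let $U'$ consist of $U$ and all vertices of chosen ears. Then $U'$ is connected, and $X$ is the set of feet of chosen ears.

To prove (a), take an $A$–$B$ cut of $U'$. Its restriction to $U$ has order at least $j$. If this order is exactly $j$, then our directed path crosses the cut by an arc of length 1. The corresponding augmenting ear contains a further edge of the cut.

To prove (b), note that by (4) at most six chosen ears contain a vertex of any given level. Thus:

**(6)** At most 12 vertices of $X$ have any given level.

Now (5) gives $|N^2[x]\cap X|\le60$ for $x\in X$. By (3), each component of $H-N[U]$ meets at most six chosen middles. A vertex of that component has at most three neighbours on each of them, since they are shortest paths. This proves (b).

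*Step 4: few levels are active.* Let $W$ and $(L,R)$ be as in (c). Call an integer *dirty* if it is within 1 of the level of an end of an edge of this cut. Call it *active* if it is dirty or is the level of a $U$-ear crossing $(L,R)$. We claim:

**(7)** At most $12q^5$ integers are active.

There are at most $6q$ dirty integers, and the other integers form at most $2q+1$ maximal intervals. Let $J$ be one of these intervals, and let $J^+$ be the set of integers within 1 of $J$. No edge of the cut has an end with level in $J^+$.

By (2), the vertices of $P_a$ with level in $J^+$ form a subpath, which therefore lies on one side of the cut. Every vertex of $U$ with label $a$ and level in $J^+$ is joined to this subpath by a path in $U$ within its own level. So it lies on the same side. By (1), whether a $U$-ear with level in $J$ crosses the cut therefore depends only on its type.

No chosen ear with level in $J$ crosses the cut. Indeed, it lies in $W$, and by (4) it contains no edge of the cut.

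Suppose that some ear of type $\tau$ with level in $J$ crosses the cut. By the last two paragraphs, no linking ear of type $\tau$ has level in $J$. So $J$ contains no whole block of $\tau$, and hence contains fewer than $2j^2$ entries of the list of $\tau$. Summing over types, $J$ contains at most $2j^4$ active integers. The total is at most $6q+(2q+1)2q^4\le12q^5$, proving (7).

*Step 5: proof of (c).* Let $Q$ be a $W$-ear from $L$ to $R$. Extend it at each end by a shortest path in $H[W]$ to $U$, which is trivial if that end is already in $U$. We obtain a walk $Q^+$ with its ends in $U$ and its internal vertices outside $U$.

Each extension has at most one vertex in $N(U)$, and the middle of $Q$ has none. So at most four terms of $Q^+$ lie in $N(U)$. Call them $y_1,\dots,y_s$, in order. By (3), the level changes only on the at most eight edges of $Q^+$ next to these terms. Hence any two levels on $Q^+$ differ by at most 8.

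We show that some level on $Q^+$ is within 1 of an active integer. This is clear if one of the extensions contains an edge of the cut. Otherwise $y_1$ has a neighbour in $L\cap U$, and $y_s$ has a neighbour in $R\cap U$. Then for some $i$, the vertex $y_i$ has a neighbour in $L\cap U$, and $y_i$ or $y_{i+1}$ has a neighbour in $R\cap U$. The part of $Q^+$ strictly between consecutive terms $y_i,y_{i+1}$ avoids $N[U]$. So $y_i$ is a foot of a $U$-ear crossing the cut, and (4) applies.

Thus every level on $Q$ is within 9 of an active integer. By (5), every vertex of $N^2[Y]\cap X$ has level within 11 of an active integer. By (6) and (7), there are at most $12\cdot23\cdot12q^5=3312q^5$ such vertices. ∎

## 4. Sparsification

Call a graph *1-sparse* if it is 79-colourable, and *2-sparse* if its edge set is the union of 79 star forests. Both properties pass to induced subgraphs. A 1-sparse $K_{1,t}$-free graph has maximum degree at most $79t$, since every vertex has fewer than $t$ neighbours of each colour.

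Put $g(p,q)=4000\,pq^6$. The next theorem holds for all graphs.

**Theorem 6.** *Let $r\in\{1,2\}$ and $p,q\ge1$. Let $U_0$ be a connected set in a graph $G$ such that $G[U_0]$ has maximum degree at most 18. For $1\le i\le p$, let $A_i,B_i$ be disjoint nonempty subsets of $U_0$. Suppose that for every $i$ and every set $Z$ of at most $g(p,q)$ vertices, $G-N^r[Z]$ has a path from $N[A_i]$ to $N[B_i]$.*

*Then there is $U\supseteq U_0$ such that $G[U]$ is $r$-sparse and $\lambda_U(A_i,B_i)\ge q$ for all $i$.*

**Proof.** We construct connected sets $U_0\subseteq U_1\subseteq\cdots$ and connected induced subgraphs $H_0\supseteq H_1\supseteq\cdots$ of $G$, with $U_s\subseteq V(H_s)$. Let $H_0$ be the component of $G$ containing $U_0$.

If $\lambda_{U_s}(A_i,B_i)<q$ for some $i$, apply Lemma 5 to $H_s,U_s,A_i,B_i$. Call the resulting sets $U_{s+1}$ and $X_s=U_{s+1}\cap N(U_s)$. Let $H_{s+1}$ be the component containing $U_{s+1}$ of
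$$H_s-\bigl(N^r_{H_s}[X_s]\setminus U_{s+1}\bigr).$$
By Lemma 5(a), there are fewer than $pq$ steps.

We must check the hypothesis of Lemma 5 at step $s$. Let $(L,R)$ be an $A_i$–$B_i$ cut of $U_s$ of order less than $q$. For each $a<s$ we have $U_{a+1}\subseteq U_s\subseteq V(H_a)$. Let $Z_a$ be the set of vertices of $X_a$ that are within distance 2, in $H_a$, of an internal vertex of a $U_s$-ear of $H_a$ crossing $(L,R)$. By Lemma 5(c), $|Z_a|\le3312q^5$.

Let $Z$ be the union of the sets $Z_a$ together with the ends of the edges of the cut. Then $|Z|\le g(p,q)$, so $G-N^r[Z]$ has a path $P$ from $N[A_i]$ to $N[B_i]$.

No edge of the cut has an end on $P$. Hence $G[U_s\cup V(P)]$ still has a path from $L$ to $R$ after the edges of the cut are deleted. A shortest such path $Q$ is a $U_s$-ear of $G$ crossing $(L,R)$, and its internal vertices lie on $P$.

Clearly $Q$ lies in $H_0$. Suppose it lies in $H_a$, where $a<s$. If an internal vertex of $Q$ were within distance $r$ of some $x\in X_a$ in $H_a$, then $x$ would belong to $Z_a$, contrary to the choice of $P$. So $Q$ lies in $H_{a+1}$. By induction $Q$ lies in $H_s$, as required.

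Let $U$ be the final set, and put $X=\bigcup_sX_s$. The set $U\setminus X$ is the union of the pairwise anticomplete sets $U_0$ and $U_{s+1}\setminus N[U_s]$. Thus $G[U\setminus X]$ has maximum degree at most 18.

For $a<s$ we have $X_s\subseteq V(H_{a+1})\setminus U_{a+1}$. So $X_s$ is at distance more than $r$ from $X_a$ in $H_a$, and hence also in $G[U]$. By Lemma 5(b) and greedy colouring, $X$ splits into 60 classes such that distinct vertices of one class are at distance more than $r$ in $G[U]$.

If $r=1$, these classes and a 19-colouring of $G[U\setminus X]$ give a 79-colouring of $G[U]$. If $r=2$, the edges of $G[U]$ incident with any one class form a star forest. The remaining edges split into 19 matchings by Vizing's theorem. ∎

## 5. The grid theorems

For $I\subseteq V(G)$, a set $S$ is a *balanced separator for $I$* if every component of $G-S$ contains at most $|I|/2$ vertices of $I$. It is standard that if $\operatorname{tw}(G)<w$, then every $I$ has a balanced separator of size at most $w$.

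The next proof begins with Gyárfás's path argument [16] and splits the path as in [8, 18, 21].

**Lemma 7.** *Let $r\in\{1,2\}$ and $w,D\ge1$. Put $h=2w+1$, $q=wD+1$ and $g=g(h^2,q)$. Suppose that every $r$-sparse induced subgraph of $G$ has maximum degree at most $D$ and treewidth less than $w$. Then every $I\subseteq V(G)$ has a balanced separator $N^r[Z]$ with $|Z|\le h(g+1)$.*

**Proof.** Suppose not. For $|Z|\le h(g+1)$, let $\beta(Z)$ be the component of $G-N^r[Z]$ containing more than half of $I$. Enlarging $Z$ can only shrink $\beta(Z)$.

We first find an induced path $P$ such that $N[P]$ is a balanced separator for $I$. Start with $v_1\in C_0:=\beta(\emptyset)$. As long as $G-N[\{v_1,\dots,v_i\}]$ has a component $C_i$ containing more than half of $I$, choose $v_{i+1}\in C_{i-1}\setminus C_i$ with a neighbour in $C_i$. This is possible because $C_{i-1}$ is connected and meets $N[v_i]$. The vertex $v_{i+1}$ is adjacent to $v_i$ and to no earlier vertex. The process ends with the desired path. In particular, $N[P]$ meets every $\beta(Z)$.

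Call a set $A$ *large* if $N[A]$ meets $\beta(Z)$ whenever $|Z|\le g$. Starting at one end, split $P$ greedily into shortest large subpaths $A_1,A_2,\dots$ and a possibly empty remainder that is not large.

Each piece $A$ has a set $Z_A$ of at most $g+1$ vertices with $N[A]\cap\beta(Z_A)=\emptyset$. For a large piece, take a set witnessing that $A$ minus its last vertex is not large, and add that vertex. If there were fewer than $h$ large pieces, then $\beta(\bigcup_AZ_A)$ would be defined and would miss $N[P]$. So $A_1,\dots,A_h$ exist.

For $|Z|\le g$, the connected set $\beta(Z)$ meets every $N[A_i]$. Apply Theorem 6 to $U_0=V(P)$ and all pairs among $A_1,\dots,A_h$. We obtain an $r$-sparse graph $G[U]$ in which every two of these sets are joined by $q$ edge-disjoint paths.

Choose one vertex from each $A_i$. Since $\operatorname{tw}(G[U])<w$, these $h$ vertices have a balanced separator $S$ in $G[U]$ with $|S|\le w$. At least $w+1$ of the connected sets $A_i$ avoid $S$. Fewer than $q$ edges of $G[U]$ are incident with $S$, so all these sets lie in one component of $G[U]-S$. This is a contradiction, since $w+1>h/2$. ∎

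The next lemma uses the contraction–uncontraction technique of [4, 19].

**Lemma 8.** *There is an absolute constant $a$ such that the following hold for every 2-sparse graph $F$ of maximum degree at most $\Delta$, where $\Delta\ge2$.*

*(i) If $w\ge2$ and $\operatorname{tw}(F)\ge(w\Delta)^a$, then $F$ has an induced subgraph of maximum degree at most 237 and treewidth at least $w$.*

*(ii) If $F$ has $m(\Delta+1)^{79}$ disjoint $A$–$B$ paths, then some induced subgraph of $F$ of maximum degree at most 237 has $m$ disjoint $A$–$B$ paths.*

**Proof.** A minimal connected set containing at most three given vertices induces a graph of maximum degree at most 3. Otherwise it has a spanning tree with at least four leaves, and one of these leaves can be deleted.

We treat the 79 star forests in turn, each time passing to an induced subgraph. Let $F'$ be the current graph. Partition $V(F')$ into the components of the current star forest restricted to $V(F')$, allowing singletons. The parts are connected and have at most $\Delta+1$ vertices. Let $\Gamma$ be obtained from $F'$ by contracting them.

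For (i), suppose $\operatorname{tw}(F')\ge(\Delta+1)x^b$ for an integer $x\ge2$. Since $\operatorname{tw}(F')+1\le(\Delta+1)(\operatorname{tw}(\Gamma)+1)$, we have $\operatorname{tw}(\Gamma)\ge x^b$. By (R1), $\Gamma$ has a subgraph of maximum degree at most 3 and treewidth at least $x$. Represent each of its edges by an edge of $F'$. In each part, keep only a minimal connected set containing the at most three ends of these edges, and keep nothing if there are no such ends. The kept vertices induce a graph of treewidth at least $x$.

For (ii), suppose $F'$ has $(\Delta+1)x$ disjoint $A$–$B$ paths. By Menger's theorem, $\Gamma$ has $x$ disjoint paths from parts meeting $A$ to parts meeting $B$. Lift them to $A$–$B$ paths of $F'$, keeping only an induced path in each part that they use.

In both cases, every vertex is now incident with at most three edges of the current star forest. After 79 rounds the maximum degree is at most 237. In (i), composing $x\mapsto(\Delta+1)x^b$ with itself 79 times gives a fixed polynomial in $x$ and $\Delta$. ∎

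The last ingredient is standard.

**Lemma 9.** *Let $d\ge1$. If every independent set of $G$ has a balanced separator $S$ with $\alpha(S)\le d$, then $\operatorname{tree-\alpha}(G)\le5d$.*

**Proof.** We prove the following by induction on $|V|$. If $W\subseteq V\subseteq V(G)$ and $\alpha(W)\le4d$, then $G[V]$ has a tree decomposition in which all bags have independence number at most $5d$ and some bag contains $W$.

If $\alpha(V)\le4d$, use one bag. Otherwise enlarge $W$ until $\alpha(W)=4d$, and take an independent set $I\subseteq W$ of size $4d$. Let $S$ be the intersection of $V$ with the given balanced separator for $I$.

For each component $C$ of $G[V]-S$, at least $d$ vertices of $I$ lie outside $C\cup S$. They are anticomplete to $C$, so $\alpha(W\cap C)\le3d$. Apply induction to $(W\cap C)\cup S\subseteq C\cup S$, and join the resulting decompositions to a new bag $W\cup S$. ∎

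**Proof of Theorem 2.** By Lemma 8(i) and (R2), every 2-sparse induced subgraph of $G$ has treewidth less than some $w=(k\Delta)^{O(1)}$. Apply Lemma 7 with $r=2$ and $D=\Delta$. Since $|N^2[Z]|\le(\Delta^2+1)|Z|$, every vertex set has a balanced separator of size at most some $d=(k\Delta)^{O(1)}$. Lemma 9 gives a tree decomposition whose bags have independence number at most $5d$. These bags have size at most $5d(\Delta+1)$. ∎

**Proof of Theorem 1.** Every 1-sparse induced subgraph of $G$ has maximum degree at most $D=79t$. By Theorem 2, it has treewidth less than some $w=(kt)^{O(1)}$. By Lemma 7 with $r=1$, every vertex set has a balanced separator $N[Z]$ with $|Z|\le(kt)^{O(1)}$. Since $G$ is $K_{1,t}$-free, $\alpha(N[Z])\le t|Z|$. Apply Lemma 9. ∎

## 6. The induced Menger theorem

**Lemma 10.** *Let $r\in\{1,2\}$, and suppose that every $r$-sparse induced subgraph of $G$ has maximum degree at most $D$. Suppose that no set $N^r[Z]$ with $|Z|\le g(1,m(D+2))$ meets every $A$–$B$ path. Then some $r$-sparse induced subgraph of $G$ has $m$ disjoint $A$–$B$ paths.*

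**Proof.** Form $G^+$ by adding two disjoint new paths $P_A$ and $P_B$. Join each vertex of $A$ to its own vertex of $P_A$, choosing these vertices at pairwise distance at least 3 along $P_A$. Do the same for $B$ and $P_B$. For every vertex $z$ of $G^+$, there is then a vertex $z'$ of $G$ with
$$N^r_{G^+}[z]\cap V(G)\subseteq N^r_G[z'].$$

Let $U_0$ consist of $P_A$, $P_B$ and a shortest $A$–$B$ path of $G$. It induces a connected graph of maximum degree at most 3. So Theorem 6 applies in $G^+$ to the pair $(V(P_A),V(P_B))$, with $q=m(D+2)$. Let $U$ be the resulting set, and let $F=G[U\cap V(G)]$.

The graph $F$ is $r$-sparse, so its vertices have degree at most $D+2$ in $G^+[U]$. A subset of $V(F)$ meeting all $A$–$B$ paths of $F$ must meet $q$ edge-disjoint $P_A$–$P_B$ paths of $G^+[U]$. It therefore has at least $m$ vertices. Apply Menger's theorem. ∎

**Proof of Theorem 3.** Let $D=79t$, and let $C$ be an integer given by (R3) for maximum degree 237. Put
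$$m_2=Ck(D+1)^{79},\qquad m_1=(D^2+1)\,g(1,m_2(D+2))+1.$$
Suppose that no set $N[Z]$ with $|Z|\le g(1,m_1(D+2))=(kt)^{O(1)}$ meets every $A$–$B$ path. Lemma 10 with $r=1$ gives an induced subgraph $G_1$ of maximum degree at most $D$ with $m_1$ disjoint $A$–$B$ paths.

Balls of radius 2 in $G_1$ have at most $D^2+1$ vertices. So Lemma 10 with $r=2$ applies to $G_1$, and gives a 2-sparse induced subgraph with $m_2$ disjoint $A$–$B$ paths. Lemma 8(ii) and (R3) finish the proof. ∎

## 7. The counterexample

The construction is related to layered wheels [22] and to the graphs of Pohoata and Davies, which consist of many paths and many vertices with a neighbour on every path. The new feature is a recursion that doubles the number of disjoint paths across the graph, while never allowing three anticomplete ones.

### Construction

The graph $G_h$ has $2^h$ numbered disjoint paths, called *rails*, which cover its vertices. The first and last vertices of rail $i$ are the $i$th *input* and the $i$th *output*. The graph $G_0$ is a single vertex.

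Given $G_h$, put $m=2^h$. A *layer* is an independent set of $m$ new numbered vertices, whose $i$th vertex serves as both its $i$th input and its $i$th output. To *concatenate* a sequence of layers and copies of $G_h$, join the $i$th output of each term to the $i$th input of the next, for all $i$.

To build $G_{h+1}$, take two disjoint concatenations, called *rows*:
$$J_0,\ L_1,\ J_1,\ L_2,\ \dots,\ L_m,\ J_m,\ C',\ J_{m+1}$$
and
$$J'_{m+1},\ C,\ J'_m,\ L'_m,\ \dots,\ L'_2,\ J'_1,\ L'_1,\ J'_0.$$
Here the $J_i,J'_i$ are copies of $G_h$, and the other terms are layers. Write $C=\{c_1,\dots,c_m\}$ and $C'=\{c'_1,\dots,c'_m\}$, and call these vertices *centres*. For each $i$, join $c_i$ to every vertex of $L_i$, and join $c'_i$ to every vertex of $L'_i$. The first row supplies rails $1,\dots,m$, and the second supplies rails $m+1,\dots,2m$.

Over all stages of the recursion there are three kinds of vertices: copies of $G_0$, centres, and other layer vertices. Each kind forms an independent set, so $G_h$ is 3-colourable. A copy of $G_0$ has neighbours only on its own rail, while adjacent vertices of the other two kinds lie on different rails. Hence $G_h$ is triangle-free. Only centres can have degree greater than 3.

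Let $n_h=|V(G_h)|$. Since $m\le n_h$,
$$n_{h+1}=2\bigl((m+2)n_h+(m+1)m\bigr)\le2^{h+4}n_h.$$
Thus $\log_2n_h\le h(h+7)/2$.

The vertices of $C$ and the rails of the first row give a $K_{m,m}$ minor in $G_{h+1}$. So $\operatorname{tw}(G_h)\ge2^{h-1}$ for $h\ge1$. By 3-colourability,
$$\operatorname{tree-\alpha}(G_h)\ \ge\ 2^{h-1}/3\ \ge\ 2^{\sqrt{2\log_2n_h}-7}.\tag{8}$$

It remains to exclude the two induced minors.

### Bottlenecks

A *traversal* of $G_h$ is a path from an input to an output. For $F\subseteq V(G_h)$, define a set $S_F(G_h)\subseteq F$ recursively. Put $S_F(G_0)=F$. For $G_{h+1}$, use the first of the following rules that applies. Inside a copy, $F$ is understood to be restricted to that copy.

1. If $F\cap C=\emptyset$, take $S_F(J_0)$.
2. If $F\cap C'=\emptyset$, take $S_F(J'_0)$.
3. Otherwise let $i$ and $i'$ be largest with $c_i,c'_{i'}\in F$, and take $F\cap(L_i\cup L'_{i'})$.

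**Lemma 11.** *The set $S_F(G_h)$ meets every traversal contained in $F$, and it lies in $N[Z]$ for some $Z\subseteq F$ with $|Z|\le2$. Consequently, $G_h$ has no three pairwise anticomplete traversals.*

**Proof.** We use induction on $h$; the case $h=0$ is trivial.

Under rule 1, no edge inside $F$ leaves $J'_{m+1}$. Every traversal in $F$ therefore starts in $J_0$ and contains a traversal of $J_0$. Rule 2 is symmetric.

Under rule 3, take $Z=\{c_i,c'_{i'}\}$. Deleting $L_i\cup L'_{i'}$ splits each row into an initial part and a final part. Every edge between an initial part and a final part is incident with some $c_a$ with $a>i$, or with some $c'_a$ with $a>i'$. None of these vertices is in $F$. This proves the first assertion.

For the last assertion, let $F$ be the union of three pairwise anticomplete traversals. Each of them meets $N[Z]$, and so contains a vertex of $Z$. This is impossible. ∎

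**Lemma 12.** *There are no distinct vertices $u,v$ of $G_h$ and seven pairwise anticomplete paths in $G_h-\{u,v\}$ that each contain a neighbour of $u$ and a neighbour of $v$.*

**Proof.** Such $u,v$ would both be centres. Say that $u$ was introduced in forming a copy of $G_{a+1}$, and $v$ in forming a copy of $G_{b+1}$, where $a\le b$.

The neighbourhood of $u$ consists of two vertices on its rail and a layer $L$. Let $J$ and $\widetilde J$ be the copies of $G_a$ just before and just after $L$, and let $R=V(J)\cup L\cup V(\widetilde J)$. Since $a\le b$, we have $v\notin R$. In $G_h-u$, the only vertices of $R$ that can have neighbours outside $R$ are the inputs of $J$ and the outputs of $\widetilde J$.

At least five of the paths meet $L$. Each of these contains a neighbour of $v$, and hence contains a traversal of $J$ or of $\widetilde J$. Three of them traverse the same copy, contrary to Lemma 11. ∎

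### Induced subgraphs of small degree

**Lemma 13.** *If $G_h[F]$ has maximum degree at most 4, then its treewidth is less than 200.*

**Proof.** Write $S(J)=S_F(J)$ for each copy $J$ in the construction. By Lemma 11, $|S(J)|\le10$.

Let $J^-$ consist of $S(J)$ and the components of $J[F\cap V(J)]-S(J)$ that contain an input of $J$. Let $J^+$ consist of $S(J)$ and the other components. Then $J^-\cap J^+=S(J)$. The inputs of $J$ in $F$ lie in $J^-$, and the outputs of $J$ in $F$ lie in $J^+$.

We prove by induction that $G_h[F]$ has a rooted tree decomposition with the following properties.

- All bags have size at most 200, and the root bag contains $S(G_h)$.
- The tree contains two ordered complete binary trees of depth $h$, both rooted at its root, called the *input tree* and the *output tree*. Their bags have size at most 70.
- If the $i$th input is in $F$, it is in the bag of the $i$th leaf of the input tree. The same holds for outputs and the output tree.

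For $h=0$, use one bag. Now consider $G_{h+1}$. For each copy $J$ of $G_h$ in the two rows, restrict its decomposition to $J^-$ and, on a separate copy of the tree, to $J^+$. Both root bags contain $S(J)$. We assemble these pieces in three steps. Throughout, only vertices of $F$ are added to bags.

*Step 1.* Let $J,M,\widetilde J$ be consecutive terms of a row, where $M$ is a layer. Identify the output tree for $J^+$ with the input tree for $\widetilde J^-$, and take unions of corresponding bags. Add the $i$th vertex of $M$ to the bag of the $i$th leaf, for every $i$.

This gives a tree decomposition $T(M)$ of the graph induced by $J^+\cup(M\cap F)\cup\widetilde J^-$. Call the identified binary tree its *spine*. Spine bags have size at most 141, and the root bag contains $S(J)\cup S(\widetilde J)$.

*Step 2.* For each $i$, add $c_i$ to all spine bags of $T(L_i)$. Then join the root of $T(L_i)$ to leaf $i$ of the spine of $T(C)$. In the spine of $T(C)$, add:

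- $S(J_i)$ to the bags on the path between leaves $i$ and $i+1$, for $1\le i<m$;
- $S(J_0)$ to the bags on the path from leaf 1 to the root;
- $S(J_m)$ to the bags on the path from leaf $m$ to the root.

Each node lies on at most three of these paths. Do the same with $c'_i,L'_i,C'$ and $J'_i$.

*Step 3.* Create a new root with bag
$$S(J_0)\cup S(J_m)\cup S(J_{m+1})\cup S(J'_0)\cup S(J'_m)\cup S(J'_{m+1}).$$
Join it to the roots of $T(C)$ and $T(C')$, and to the roots of the decompositions of
$$J_0^-,\qquad (J'_{m+1})^-,\qquad J_{m+1}^+,\qquad (J'_0)^+.$$

The result is a tree decomposition of $G_{h+1}[F]$. Indeed, edges inside copies are covered by induction, the new rail edges by Step 1, and the remaining edges by Step 2. The bags containing a new centre form a subtree by Step 2. For each copy $J$, Steps 2 and 3 connect the roots for $J^-$ and $J^+$ through bags containing $S(J)$.

Under rule 1 or 2, the new root bag already contains $S(G_{h+1})$. Under rule 3, add $S(G_{h+1})$ to the new root bag and to all spine bags. This preserves the decomposition, because these nodes form a subtree and the added vertices previously occurred only in spine bags.

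Spine bags now have size at most $141+1+30+10\le200$, and the root bag has size at most 70. No other bag has grown.

The new input tree consists of the new root and the input trees for $J_0^-$ and $(J'_{m+1})^-$. The new output tree consists of the new root and the output trees for $J_{m+1}^+$ and $(J'_0)^+$. These trees contain no spine node, so their bags have size at most 70. This completes the induction. ∎

**Proof of Theorem 4.** By Lemma 13 and (R4), some fixed wall is an induced minor of no $G_h$. By Lemma 12 and (R5) with $l=7$, some fixed $K_{t,t}$ is an induced minor of no $G_h$. Increase $t$ so that the $t\times t$ wall is excluded as well. The graphs $G_h$ are triangle-free, and (8) gives the required bound. ∎

## 8. Open problems

Gartland and Lokshtanov conjectured that graphs excluding a planar induced minor have balanced separators of the form $N[Z]$ with $|Z|$ bounded. The proof of Theorem 1 gives such separators for $K_{1,t}$-free graphs. We do not settle the general case. Theorem 6 applies to every graph, but without an excluded star a foot of an ear may have many neighbours in $U$.

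It also remains to close the gap between the lower bound $2^{\Omega(\sqrt{\log n})}$ of Theorem 4 and the upper bound $2^{O((\log n)^{1-\varepsilon})}$ of [9].
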